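\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\cc}{\operatorname{cc}}
\newcommand{\imb}{\operatorname{imb}}
\newcommand{\proc}[1]{\textup{\textsc{#1}}}
\newcommand{\node}[2]{\langle #1,#2\rangle}

\title{Implicit Forests for Deterministic Connectivity\\ in Nearly Quadratic Time and $O(\log^2 n)$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An algorithm that may read a graph freely but can write very little has to recompute what it cannot store. For undirected connectivity, the best published tradeoffs between time and memory are randomized. The known deterministic algorithms with polylogarithmic memory run in polynomial time, but with large exponents. We show that the randomness can be removed at almost no cost in time. For every $\eps>0$, the connected components of a graph with $n$ vertices and $m$ edges can be listed deterministically with $O(\log^2 n)$ bits of memory in time $O((m+n)n^{1+\eps})$. For simple graphs with sorted adjacency arrays the time is $O(n^{2+\eps})$. Up to the factor $n^\eps$, these are the running times of the simple random walk and of the Metropolis walk. We also obtain a deterministic time--space tradeoff for all larger memory sizes, and a deterministic connectivity oracle built with a sublinear number of writes. The main tool is an \emph{implicit forest}, which shrinks a graph by a factor of about $K$ while making access to it only $K^\eps$ times more expensive.
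\end{abstract}

\section{Introduction}

In several memory technologies a write costs much more than a read, and in many applications the input cannot be modified at all. Both settings raise the question of how much extra reading is needed when little can be written. Ben-David, Blelloch, Fineman, Gibbons, Gu, McGuffey and Shun~\cite{BenDavid} studied this question for graph connectivity. Their \emph{implicit decomposition} stores a random sample of the vertices and recovers everything else by local search. On a bounded-degree graph it gives a connectivity oracle with $O(n/k)$ writes and $O(kn)$ operations in expectation.

The same product $n^2$ appears in the older theory of time--space tradeoffs. A random walk decides $s$--$t$ connectivity in $O(mn)$ time and logarithmic space~\cite{AKLLR}. With $S$ words the time drops to $\Ot(mn/S)$~\cite{Feige}, and to $\Ot(m+n^2/S)$ with a Metropolis walk~\cite{Kosowski}. All of these algorithms are randomized. Randomness is not needed to save \emph{space}: Nisan~\cite{Nisan} achieves polynomial time with $O(\log^2n)$ bits, and Reingold~\cite{Reingold} with $O(\log n)$ bits. Their running times, however, are polynomials of high degree. Even with about $\sqrt n$ words, the deterministic tradeoff of Barnes and Ruzzo~\cite{BR} is a factor of $n$ slower than the randomized one.

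This paper asks whether a deterministic algorithm with small memory can be as fast as a random walk. We show that it can, up to a factor $n^\eps$. Table~\ref{tab:results} compares the bounds. Throughout, $\eps>0$ is an arbitrary constant, hidden constants may depend on it, and $\Ot$ hides polylogarithmic factors in $n$.

\begin{table}[t]
\centering
\begin{tabular}{llll}
\toprule
 & Source & Space (bits) & Time\\
\midrule
Randomized & Aleliunas et al.~\cite{AKLLR} & $O(\log n)$ & $O(mn)$\\
 & Feige~\cite{Feige} & $\Ot(S)$ & $\Ot(mn/S)$\\
 & Kosowski~\cite{Kosowski} & $\Ot(S)$ & $\Ot(m+n^2/S)$\\
\midrule
Deterministic & Barnes and Ruzzo~\cite{BR} & $\Ot(S)$, $S\ge\sqrt n$ & $\Ot(mn^2/S)$\\
 & Barnes and Ruzzo~\cite{BR} & $\Ot(n^{1/\lambda})$ & $n^{O(\lambda)}$\\
 & Nisan~\cite{Nisan} & $O(\log^2 n)$ & $n^{O(1)}$\\
 & Reingold~\cite{Reingold} & $O(\log n)$ & $n^{O(1)}$\\
\midrule
Deterministic & Theorem~\ref{thm:main}(a) & $O(\log^2 n)$ & $O(mn^{1+\eps})$\\
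 & Theorem~\ref{thm:main}(b) & $O(\log^2 n)$ & $O(n^{2+\eps})$\\
 & Theorem~\ref{thm:tradeoff} & $\Ot(S)$ & $\Ot(m(n/S)^{1+\eps})$\\
\bottomrule
\end{tabular}
\caption{Undirected $s$--$t$ connectivity with $n$ vertices and $m\ge n$ edges. The input representation is described in Section~\ref{sec:prelim}.}
\label{tab:results}
\end{table}

\paragraph{Connectivity with polylogarithmic memory.}
Our main result computes all the components, and so in particular decides $s$--$t$ connectivity.

\begin{theorem}\label{thm:main}
A deterministic algorithm with $O(\log^2n)$ bits of memory can output the vertices of an undirected graph, each once and grouped by connected component,
\begin{enumerate}
\item[(a)] in time $O((m+n)n^{1+\eps})$;
\item[(b)] in time $O(n^{2+\eps})$, if the graph is simple and its adjacency arrays are sorted.
\end{enumerate}
\end{theorem}

For dense graphs, part (b) is almost linear in the size of the input.

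The algorithm merges the vertices into larger and larger clusters, none of which is ever stored. Contracting a graph recursively in small space is an old idea. Its difficulty is that the cost of one access to the contracted graph is multiplied at every level. With an implicit decomposition, shrinking the graph by a factor $K$ raises the cost of traversing it by about $K$. We lower this overhead to $K^\eps$ with two constructions.

The first is an \emph{implicit forest}. It groups the vertices of a bounded-degree graph into shallow trees, in which both parents and children can be found cheaply. The second turns any set $R$ of edges into a matching between clusters, which leaves every group of clusters whose boundary contains an odd number of edges of $R$. A few such matchings give a bounded-degree graph on the clusters, to which the first construction applies again.

Each level is described by $O(\log n)$ bits, and these bits can be found by search. The search needs one boundary edge for each group of clusters. In part (a), finding these edges is the only step that takes more than $(m+n)n^\eps$ time, and its cost is added over the levels rather than multiplied.

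\paragraph{Larger memory and sublinear writes.}
Stopping the construction early gives a deterministic version of Feige's tradeoff.

\begin{theorem}\label{thm:tradeoff}
For every $1\le S\le n$, undirected $s$--$t$ connectivity can be decided deterministically with $O(S\log n+\log^2n)$ bits in time $\Ot((m+n)(n/S)^{1+\eps})$.
\end{theorem}

It also gives a deterministic counterpart of the connectivity oracle of~\cite{BenDavid}.

\begin{theorem}\label{thm:oracle}
For every $1\le k\le m+n$, a connectivity oracle can be built deterministically with $O((m+n)/k+\log n)$ writes and $\Ot((m+n)k^{1+\eps})$ operations. A query returns the component label of a vertex with no writes and $\Ot(k^{1+\eps})$ operations in the worst case. The symmetric memory is $O(\log n)$ words.
\end{theorem}

Compared with~\cite{BenDavid}, this loses a factor $\Ot(k^\eps)$ in operations. In return all bounds hold in the worst case, and the symmetric memory does not grow with $k$.

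\section{Preliminaries and Related Work}\label{sec:prelim}

The input $G$ is an undirected graph on $\{1,\dots,n\}$ with $m\le n^{O(1)}$ edges. We write $\mu=m+n$ and assume that $n$ exceeds a suitable constant. A \emph{port} is a position in the adjacency array of a vertex, so every edge has two ports, which are \emph{opposite} to each other. The \emph{boundary} $\delta(C)$ of a vertex set $C$ consists of the edges with exactly one end in $C$. The number of components of a graph $H$ is $\cc(H)$.

\paragraph{Computation models.}
We use a word RAM with $\Theta(\log n)$-bit words, read-only input and write-only output. We assume that the degree of a vertex and the opposite of a port can be found in $\polylog n$ time. The same assumption is made in~\cite{BenDavid,Kosowski}. It holds if the arrays have cross pointers, and for simple graphs whose arrays are sorted or whose degrees are bounded. Theorem~\ref{thm:oracle} is stated for the Asymmetric RAM~\cite{BFGGS}, which has a small symmetric memory and a large memory. Only writes to the large memory are counted as writes.

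Our algorithms consist of deterministic procedures, named in small capitals, that call one another. The \emph{cost} of a call is the number of procedure calls it causes, itself included. Consecutive calls will be separated by at most $\polylog n$ machine steps, so time is $\Ot(\text{cost})$. A call may be given a \emph{limit} $T$, and is then abandoned when its cost is about to exceed $T$. The caller pays at most $T$. It learns whether the call finished and, if so, what it cost. Nested limits need only a global counter and one deadline per stack frame.

We use one external result, the construction of almost independent sample spaces.

\begin{lemma}[\cite{NN,AGHP}]\label{lem:gen}
Let $t\ge1$ and $0<\xi\le1$ be constants and let $2\le Q\le n^{O(1)}$. There is a family of $(Q\log n)^{O(t)}$ functions from $O(\log n)$-bit names to $\{0,\dots,Q-1\}$ with the following property. On any $t'\le t$ distinct names, a uniformly chosen member takes any prescribed values with probability $(1\pm\xi)Q^{-t'}$. A member is specified by $O(\log n)$ bits and is evaluated in $\polylog n$ time with $O(\log^2n)$ bits of scratch space.
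\end{lemma}

The cited papers construct almost independent bits. Values are obtained by reading a slightly longer block of bits modulo $Q$.

\paragraph{Related work.}
Broder et al.~\cite{BKRU} began the study of randomized tradeoffs that led to~\cite{Feige,Kosowski}. Aryanfard et al.~\cite{Aryanfard} recently reviewed this line and extended it to changing graphs, with a deterministic algorithm for the case of forests. Deterministic work has mostly aimed at reducing space~\cite{Nisan,NSW,Trifonov,Reingold}. A recent preprint~\cite{OpenAI} proves $\mathsf L=\mathsf{BPL}$, a statement that leaves the polynomial running time unspecified. Superlinear time lower bounds are known for restricted graph automata~\cite{BBRRT,Edmonds}. We claim no lower bound for general machines.

Several of our ingredients come from earlier work. Sampling centers and finding them by local search is the idea of~\cite{BenDavid}. Recursive contraction in small space is used in~\cite{BR,NSW,Trifonov}. Our shortcut edges are a bounded-degree variant of the Thorup--Zwick emulator~\cite{TZ}, and their analysis follows that of hopsets~\cite{HP}. Walking along a cycle of a permutation until an element of higher priority appears is a technique of in-place permutation~\cite{FMP}. Adding edge labels modulo two so that internal edges cancel comes from graph sketching~\cite{AGM,KKM}. Fixing short seeds one level at a time is the strategy of~\cite{Nisan}, and Lemma~\ref{lem:choose} follows the inductive proof of the Schwartz--Zippel lemma~\cite{Schwartz}.

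\section{Implicit Forests}\label{sec:forest}

Fix an integer $J\ge2$. Let $q$ be an integer that is sufficiently large in terms of $J$, and put $K=q^J$. Both are constants. Inequalities such as $(3/4)^q\le1/K$ are used without comment. The goal is to shrink a graph by a factor of about $K$ while raising its cost by a power of $q$ that does not depend on $J$.

\begin{definition}
An \emph{implicit graph} is a simple undirected graph $H$ whose vertices have $O(\log n)$-bit names, with a procedure $\proc{Nbr}(v)$ that returns the neighbors of $v$. Its cost is the sum of the costs of $\proc{Nbr}(v)$ over all $v$.

An \emph{implicit forest} for $H$ is a rooted forest on the vertices of $H$ in which every tree lies within one component of $H$. Its edges need not be edges of $H$. It comes with procedures $\proc{Up}(v)$ and $\proc{Down}(v)$ that return the parent, if any, and the children of $v$. Its cost is the sum of the costs of both procedures over all $v$.
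\end{definition}

\begin{theorem}\label{thm:forest}
Let $H$ be an implicit graph with maximum degree at most $q$, cost at most $W$, and at most $N$ non-isolated vertices, where $1\le N\le W$. There is a family of $\polylog n$ seeds, of $O(\log n)$ bits each, such that:
\begin{itemize}
\item every seed defines an implicit forest for $H$ of height less than $q$, in which each vertex has at most $q^3$ children;
\item for some seed the forest has cost at most $q^{14}W$ and at most $\cc(H)+48N/K$ trees;
\item a call to \proc{Up} or \proc{Down} keeps $O(1)$ words on the stack, apart from its calls to \proc{Nbr}.
\end{itemize}
\end{theorem}

We first add shortcut edges, so that most vertices are a few hops away from a small set of \emph{anchors}. We then split a multiple of the resulting graph into random closed tours. A tour can be followed in both directions, and this lets a parent find its children. We describe the construction with independent random choices at the vertices, and replace them by a seed at the end.

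An isolated vertex is recognized by one call to \proc{Nbr} and forms a tree by itself. In the rest of this section, vertices are non-isolated. Since the cost of \proc{Nbr} may vary greatly between vertices, we set
\[
u=\lceil W/N\rceil,\qquad w(v)=\lceil \mathrm{cost}(\proc{Nbr}(v))/u\rceil\ge1,
\]
and call $w(v)$ the \emph{weight} of $v$. Then $\sum_v w(v)\le2N$ and $uN\le2W$.

\subsection{Shortcuts}

Each vertex $v$ draws $r(v)$ uniformly from $\{1,\dots,K\}$. For $0\le a\le J$ let
\[
T_a=\{v: r(v)\le w(v)q^{J-a}\},\qquad\text{so that}\qquad \Pr[v\in T_a]=\min\{1,w(v)/q^a\}.
\]
These sets are nested, and $T_0$ contains every vertex. The \emph{level} of $v$ is the largest $a$ with $v\in T_a$.

Breadth-first search from $v$ orders the component of $v$ in a way that does not depend on the random choices. If $v$ has level $a<J$, its \emph{ball} $B(v)$ consists of the vertices that precede the first vertex of $T_{a+1}$ in this order. If there is no such vertex, the ball is the whole component. For a vertex $v$ of level $a<J$ we use the following terms.
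\begin{itemize}
\item A \emph{peer} of $v$ is another vertex $v'$ of level $a$ with $v'\in B(v)$ and $v\in B(v')$.
\item $v$ \emph{overflows} if $B(v)$ has weight more than $q^{a+2}$ or has more than $q^2$ vertices of level $a$.
\item $v$ is \emph{blocked} if some vertex of level $a$ in $B(v)$, possibly $v$ itself, overflows.
\item $v$ is a \emph{leader} if it does not overflow, $B(v)$ is its whole component, and $v$ has the smallest name among the vertices of level $a$ in it.
\end{itemize}
A component has at most one leader, because a leader has the highest level in its component. The \emph{anchors} are the vertices of $T_J$, the blocked vertices and the leaders.

Let $H^+$ be $H$ with an edge added between every two peers. Let $H^*$ be $H$ with an edge added between every two peers of which neither overflows. The maximum degree of $H^*$ is at most $q+q^2\le2q^2$. To \emph{inspect} $v$ means to find its neighbors in $H^*$ and decide whether it is an anchor.

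\begin{lemma}\label{lem:inspect}
A vertex can be inspected with $O(1)$ calls to \proc{Nbr}. The expected total cost of inspecting every vertex once is at most $q^5W$. The expected number of anchors that are not leaders is at most $3N/K$.
\end{lemma}

\begin{proof}
One call of cost at most $uw(v)$ gives the weight of $v$ and hence its level $a$. If $a=J$, nothing more is needed. Otherwise we explore $B(v)$ in breadth-first order, calling \proc{Nbr} with limit $uq^{a+1}$. A vertex whose call is abandoned has weight more than $q^{a+1}$, and so belongs to $T_{a+1}$. For any other vertex we learn the weight, the level and the neighbors. We stop as soon as the ball is complete or overflows. The exploration costs at most $uq^{a+2}+uq^{a+1}\le 2uq^{a+2}$.

If $v$ does not overflow, we explore in the same way the balls of the other vertices of level $a$ in $B(v)$. This gives all the required information, with at most $q^2$ explorations in all. Level $a$ has probability at most $w(v)/q^a$, so the expected cost is at most $uw(v)(1+2Jq^4)$. The sum over $v$ is at most $4W(1+2Jq^4)\le q^5W$.

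Fix $v$ and $a<J$. The shortest prefix of the search order that has weight more than $q^{a+2}$ avoids $T_{a+1}$ with probability at most $e^{-q}$. Given $T_a$, each of its vertices lies in $T_{a+1}$ independently with probability at least $1/q$. So the first $q^2$ vertices of $T_a$ in the order also avoid $T_{a+1}$ with probability at most $e^{-q}$. Hence $v$ overflows with probability at most $2Je^{-q}$.

If $v$ is blocked, one of the first $q^{J+1}$ vertices in its search order overflows. This has probability at most $2Jq^{J+1}e^{-q}\le1/K$. Finally, the expected size of $T_J$ is at most $2N/K$.
\end{proof}

Let $d$ denote distance in $H$, with infinite distance to an unreachable set. Put $\Lambda=K^2$. The next lemma holds for every outcome of the random choices.

\begin{lemma}\label{lem:hops}
If $0\le a\le J$ and $d(x,T_a)\le\Lambda$, then $H^+$ has a path with at most $q/2-1$ edges from $x$ to $T_a$.
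\end{lemma}

\begin{proof}
The case $a=0$ is trivial. Two distinct vertices of level $a<J$ are peers whenever each is strictly closer to the other than to $T_{a+1}$. Let $c_0=2$ and $c_{a+1}=3c_a+4$. For $0\le a<J$ we find numbers $h_a$ and $g_a$ with the following properties.
\begin{itemize}
\item[$(A_a)$] If $c_a\,d(x,x')\le\Lambda$ and $c_a\,d(x,x')<d(x,T_{a+1})$, then $x$ and $x'$ are at most $h_a$ apart in $H^+$.
\item[$(B_a)$] If $d(x,T_{a+1})\le\Lambda$ and $z$ is a nearest vertex of $T_{a+1}$, then $x$ and $z$ are at most $g_a$ apart in $H^+$.
\end{itemize}
Under the hypothesis of $(A_0)$, the vertices $x$ and $x'$ are equal or are peers of level $0$. So $h_0=1$.

Assume $(A_a)$, and follow a shortest path of $H$ from $x$ to $z$. If the remaining distance is $\rho>0$, then $\rho$ is also the distance from the current vertex to $T_{a+1}$. When $\rho\ge2c_a$, we advance by $\lfloor\rho/(2c_a)\rfloor$ using $(A_a)$. Otherwise we advance by one edge. Either way $\rho$ falls by at least $\rho/(4c_a)$. This proves $(B_a)$ with $g_a=h_a(4c_a\ln\Lambda+1)$.

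Now assume $(A_a)$ and $(B_a)$, and let $x,x'$ satisfy the hypothesis of $(A_{a+1})$. Write $\rho=d(x,x')$. If $c_a\rho<d(x,T_{a+1})$, we apply $(A_a)$. Otherwise let $y$ and $y'$ be nearest vertices of $T_{a+1}$ to $x$ and $x'$. Then
\[
d(x,y)\le c_a\rho,\qquad d(x',y')\le(c_a+1)\rho\le\Lambda,\qquad d(y,y')\le(2c_a+2)\rho .
\]
Both $y$ and $y'$ are within $(c_a+2)\rho$ of $x$. Their distances to $T_{a+2}$ therefore exceed $(c_{a+1}-c_a-2)\rho=(2c_a+2)\rho$. So they have level exactly $a+1$, and they are equal or are peers. Applying $(B_a)$ at both ends proves $(A_{a+1})$ with $h_{a+1}=2g_a+1$.

Every $g_a$ is at most $(\log q)^J$ times a constant that depends only on $J$. This is at most $q/2-1$.
\end{proof}

\begin{lemma}\label{lem:near}
For each vertex $x$, with probability at least $1-1/K$ there is a path with at most $q/2$ edges in $H^*$ from $x$ to an anchor.
\end{lemma}

\begin{proof}
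With probability at least $1-(1-1/K)^{\Lambda}\ge1-1/K$, either the component of $x$ has at most $\Lambda$ vertices or $d(x,T_J)\le\Lambda$. Assume this, and let $a$ be the highest level in the component. By Lemma~\ref{lem:hops}, $x$ reaches $T_a$ with at most $q/2-1$ edges of $H^+$. If $a=J$, it has reached an anchor. If $a<J$, any two vertices of level $a$ in the component are peers. At most one more edge then leads to the one with the smallest name, which is a leader or overflows, and so is an anchor.

Cut this path at its first anchor. Every remaining edge between peers starts at a vertex that is not blocked. Neither of its ends overflows, so it belongs to $H^*$.
\end{proof}

\subsection{Tours}

Give each vertex $v$ a set $P(v)$ of \emph{slots}. There is one \emph{home} slot, and there are slots $(v',1),\dots,(v',q)$ for each neighbor $v'$ in $H^*$. Thus $|P(v)|\le3q^3$. A \emph{state at $v$} is a pair $(v,p)$ with $p\in P(v)$. Let $\mathrm{flip}$ exchange the states $(v,(v',i))$ and $(v',(v,i))$, and fix every home state. Choose independent uniform permutations $\sigma_v$ of the sets $P(v)$, and define
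\[
\pi(v,p)=\mathrm{flip}(v,\sigma_v(p)).
\]
This is a permutation of the states, and we call its cycles \emph{tours}. A tour stays in one component of $H$. It can be followed forward or backward with one inspection for each state visited.

\begin{lemma}\label{lem:tour}
Fix $H^*$. If $x$ and $z$ are at most $q/2$ apart in $H^*$, their home states lie on the same tour with probability at least $1/4$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the tour through the home state of $x$. Fix a vertex $v$ and all permutations other than $\sigma_v$. This determines whether $\Gamma$ contains a state at $v$ and, if it does, the first such state $(v,p_0)$. For $v=x$ this is the home state.

For $p\in P(v)$, start at $\mathrm{flip}(v,p)$ and apply $\pi$ zero or more times until a state at $v$ is reached. Call this state $(v,\tau(p))$. The map $\tau$ does not depend on $\sigma_v$. It is a permutation, since it is the first-return map of $\pi$ when $\sigma_v$ is the identity. The first-return map of $\pi$ to the states at $v$ is $\tau\sigma_v$, which is therefore uniform. The slots of $v$ that $\Gamma$ uses form the cycle of $p_0$ under $\tau\sigma_v$.

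In a uniform permutation, the cycle of a given element avoids a given set of $i$ elements with probability at most $1/(i+1)$. If $\Gamma$ contains a state $(v,(v',i))$, the preceding state is at $v'$. So, given that $\Gamma$ visits $v$, it misses a given neighbor $v'$ with probability at most $1/(q+1)$. A union bound along a shortest path shows that $\Gamma$ visits $z$ with probability at least $1/2$. Given that it does, it contains the home state of $z$ with probability at least $1/2$.
\end{proof}

\subsection{Parents and children}

Take $q$ independent copies $\pi_1,\dots,\pi_q$ of $\pi$. Let $A=\lceil\log_2K\rceil\le q/8$ and $L=3q^6K$. Each vertex draws an independent \emph{rank} in $\{0,\dots,A\}$ that is at least $a$ with probability $2^{-a}$. The rank of every anchor is then reset to $A$. A home state has the rank of its vertex.

Vertices of rank $A$ are roots. A vertex $x$ of rank $a<A$ makes one \emph{search} in each $\pi_i$, moving forward from its home state. The search \emph{succeeds} with $z$ when it reaches the home state of a vertex $z$ of rank greater than $a$. It stops and \emph{fails} if, without success, it returns to its start, reaches $q$ other home states of rank $a$, or makes $L$ steps. $\proc{Up}(x)$ returns the result of the first successful search. If all searches fail, $x$ is a root.

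$\proc{Down}(z)$ makes one walk for each $i$ and each $a$ less than the rank of $z$. The walk moves backward in $\pi_i$ from the home state of $z$. It stops when it reaches a home state of rank greater than $a$, has met $q$ home states of rank $a$, or has made $L$ steps. It \emph{collects} the vertices of rank $a$ whose home states it has met. Every vertex whose search succeeds with $z$ is collected by one of these walks. The procedure calls \proc{Up} on the collected vertices and returns those whose parent is $z$.

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
For every outcome, ranks increase toward the root, so the height is at most $A<q$. A vertex collects at most $q^2A\le q^3$ others. All loops have constant length, which gives the bound on the stack.

\emph{Cost.} Let $\Phi$ be the sum, over all states, of the cost of inspecting the vertex of the state. By Lemma~\ref{lem:inspect}, $\mathbb E[\Phi]\le3q^8W$.

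Fix $\pi_i$ and a state. A search of rank $a$ that visits this state starts at one of the last $q+1$ home states of rank $a$ at or before it on its tour. No search visits a state more than twice. So all searches in $\pi_i$ together visit the state at most $2(q+1)A\le q^2$ times. Calling \proc{Up} on every vertex therefore costs at most $2q^3\Phi$.

For fixed $i$ and $a$, the backward walks visit each state at most twice and collect each vertex at most once. So the walks cost at most $2qA\Phi$, and \proc{Down} calls \proc{Up} at most $q$ times on each vertex. The total cost is at most $3q^4\Phi$, plus $4W$ for the isolated vertices. Its expectation is at most $q^{13}W$.

\emph{Number of trees.} Leaders and isolated vertices account for at most $\cc(H)$ roots. Let $Y$ be the number of other roots. Each of them falls under one of the following cases.
\begin{enumerate}
\item It is an anchor, or it drew rank $A$. By Lemma~\ref{lem:inspect}, the expected number of these is at most $4N/K$.
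\item None of the $q$ tours through its home state contains the home state of an anchor. By Lemmas~\ref{lem:near} and~\ref{lem:tour}, this has probability at most $1/K+(3/4)^q\le2/K$.
\item One of its searches meets $q$ other home states of its own rank $a$. The home states on a tour belong to distinct vertices, whose ranks are independent once $H^*$, the anchors and the tours are fixed. A vertex of rank at least $a$ has rank exactly $a$ with probability at most $1/2$. So this case has probability at most $q2^{-q}\le1/K$.
\item One of its searches makes $L$ steps. There are at most $3q^3N$ states, so all searches together make at most $q\cdot q^2\cdot3q^3N$ steps. At most $N/K$ searches make $L$ steps.
\end{enumerate}
The list is complete, because a search whose tour contains the home state of an anchor cannot fail by returning to its start. Hence $\mathbb E[Y]\le8N/K$.

\emph{Seeds.} All random choices of one vertex can be read from a uniform value in a range of constant size $Q=K2^A((3q^3)!)^q$. A call to \proc{Up} or \proc{Down} reads the values of at most $t$ vertices, for a constant $t$. The total cost and $Y$ are thus sums of nonnegative functions, each computed by a decision tree of depth at most $t$ on these values.

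Draw the values from the family of Lemma~\ref{lem:gen} with $\xi=1$. This at most doubles the probability of each leaf, and so at most doubles both expectations. By Markov's inequality, some member of the family gives both $Y\le48N/K$ and cost at most $6q^{13}W\le q^{14}W$.
\end{proof}

\section{Graph Connectivity}\label{sec:conn}

This section stacks implicit forests into a hierarchy of clusters and proves Theorem~\ref{thm:main}(a). Put
\[
\beta=q^{22},\qquad \gamma=100/K,\qquad \eta=22/(J-1).
\]
Each new layer multiplies the cost by at most $\beta$ and the number of surplus clusters by at most $\gamma$. Since $q\ge100$, we have $\beta\le\gamma^{-\eta}$. We can make $\eta$ as small as we like by increasing $J$.

\subsection{The hierarchy}

A hierarchy of depth $j$ is a rooted forest $F_j$ whose \emph{nodes} are divided into layers $0,\dots,j$. Layer $0$ has a node $\node v0$ for every vertex $v$ of $G$. Below it, also in layer $0$, is a balanced binary tree whose leaves are the ports of $v$. The roots of $F_j$ are the nodes $\node vj$ for $v$ in a set $V_j$, where $V_0$ is the vertex set of $G$. The \emph{cluster} of $v\in V_j$ consists of the vertices $x$ for which $\node x0$ lies in the tree of $\node vj$. We identify $v$ with its cluster.

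To pass from $F_j$ to $F_{j+1}$ we take an implicit forest on $V_j$. Layer $j+1$ has a node $\node v{j+1}$ for every $v\in V_j$. Its children are $\node vj$ and the nodes $\node x{j+1}$ with $x\in\proc{Down}(v)$. The roots of the implicit forest form $V_{j+1}$.

Procedures \proc{Parent} and \proc{Children} navigate the hierarchy. In layer $0$ they have cost $1$, and in a higher layer they make one call to that layer's \proc{Up} or \proc{Down}. Let $\kappa(\nu)$ be their combined cost at the node $\nu$. Let $\kappa^*(\nu)$ be the sum of $\kappa$ over the subtree of $\nu$. This bounds the cost of \emph{listing} the subtree by depth-first search. Choose $W_0=\Theta(\mu\log n)$ to be at least the sum of $\kappa^*$ over layer $0$, and put $W_i=\beta^iW_0$.

\begin{definition}
A hierarchy is \emph{valid} if every cluster lies within a component of $G$ and every layer $i\ge1$ satisfies the following conditions. The sum of $\kappa$ over the layer is at most $W_i$. Each of its nodes has at most $q^3+1$ children. A path from a root to a leaf has at most $q$ nodes in the layer. The \emph{excess} of the hierarchy is $|V_j|-\cc(G)$.
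\end{definition}

A valid hierarchy has excess $0$ exactly when its clusters are the components. If the excess is at most $E$, then at most $2E$ clusters share their component with another cluster.

We can enumerate $V_j$ at cost $O(W_j)$. For each vertex $v$, we call \proc{Parent} on $\node v1,\node v2,\dots$ until one of these nodes has a parent in its own layer or layer $j$ is finished. A \emph{pass} over a union $C$ of clusters lists their trees, and so visits every vertex and port of $C$ once. A pass over all clusters costs at most $2W_j$.

\subsection{Matching clusters by parity}

A cluster may have very many boundary edges. To apply Theorem~\ref{thm:forest} we need a bounded-degree graph on the clusters whose edges can be found from both ends.

\begin{lemma}\label{lem:match}
Let $F_j$ be valid, and let $R$ be a set of edges of $G$ whose membership can be tested in $\polylog n$ time. There is a matching on $V_j$, with a procedure $\proc{Mate}(v)$ that returns the partner of $v$ if it has one, such that:
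\begin{enumerate}
\item[(i)] matched clusters lie in the same component of $G$;
\item[(ii)] if $C$ is a union of clusters and $|R\cap\delta(C)|$ is odd, then some cluster in $C$ is matched to a cluster outside $C$;
\item[(iii)] the total cost of $\proc{Mate}(v)$ over $v\in V_j$ is at most $q^5W_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a node \emph{odd} if its subtree contains an odd number of ports of edges of $R$. Form a graph on the nodes as follows. Link every odd node that is not a root to its parent. For every edge of $R$, link its two leaves. The nodes with an odd number of links are exactly the odd roots.

At each node, pair the incident links consecutively in a fixed order. This leaves one link unpaired at each odd root. The pairings split the links into closed trails and trails that join two distinct odd roots. The trails of the second kind define a perfect matching on the odd roots.

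A trail moves inside trees and along edges of $G$, which proves (i). If $|R\cap\delta(C)|$ is odd, then $C$ contains an odd number of ports of edges of $R$. It therefore contains an odd number of odd roots, which proves (ii).

$\proc{Mate}(v)$ follows the trail from $\node vj$, if this root is odd. At each node $\nu$ it lists the subtree to learn the parities of the children, and it calls \proc{Parent}. This costs at most $\kappa^*(\nu)$ and determines the next link. Over all $v$, each link is crossed at most twice. A node has at most $q^3+2$ links, so it is visited at most $3q^3$ times.

For $i\ge1$, a node lies in the subtrees of at most $q$ nodes of layer $i$. The sum of $\kappa^*$ over layer $i$ is therefore at most $q(W_0+\dots+W_i)\le2qW_i$. This bound also holds for $i=0$. The total cost is at most $n+3q^3\cdot4qW_j\le q^5W_j$.
\end{proof}

\subsection{Choosing the edge set}

We next find a set $R$ with a short description that has odd intersection with many given boundaries.

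\begin{lemma}\label{lem:choose}
Let $F_j$ be valid, and let $\mathcal C$ be a family of disjoint sets, each a union of at most $K$ clusters. Suppose that a deterministic routine enumerates the sets $C\in\mathcal C$, each with an edge $f_C\in\delta(C)$, in time $T$. In time $\Ot(T+W_j)$ we can find a set $R$ such that $|R\cap\delta(C)|$ is odd for at least a quarter of the sets $C\in\mathcal C$. The set $R$ is described by $O(\log n)$ bits and has a $\polylog n$-time membership test.
\end{lemma}

\begin{proof}
Name each edge $e$ by the smaller of its two ports. Write this name as digits $e_1,\dots,e_d$ in base $b=\lceil\log_2n\rceil$, where $d=O(\log n/\log b)$. Let $\mathbb F$ be a field of characteristic $2$ with $2db\le|\mathbb F|<4db$. We choose $\lambda_1,\dots,\lambda_d\in\mathbb F$ one at a time. With the convention $0^0=1$, define
\[
Z_i(C)=\sum_{e}\ \prod_{l\le i}\lambda_l^{e_l},
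\]
where $e$ ranges over the edges of $\delta(C)$ that agree with $f_C$ in digits $i+1,\dots,d$. One pass over $C$ computes $Z_i(C)$. We add the term of the edge at every port of $C$ whose edge has the required digits, and the edges inside $C$ cancel.

We have $Z_0(C)=1$. As a polynomial in $\lambda_i$, the sum $Z_i(C)$ has degree less than $b$, and one of its coefficients is $Z_{i-1}(C)$. So if $Z_{i-1}(C)\ne0$, then $Z_i(C)$ vanishes for at most a fraction $1/(2d)$ of the values of $\lambda_i$. We try all values and keep the one that maximizes the number of sets with $Z_i(C)\ne0$. In the end $Z_d(C)\ne0$ for at least a fraction $(1-1/(2d))^d\ge1/2$ of the sets.

A uniformly chosen $\mathbb F_2$-linear map $\psi:\mathbb F\to\mathbb F_2$ sends a given nonzero element to $1$ with probability $1/2$. We try all $|\mathbb F|$ maps and keep the one that maximizes the number of sets with $\psi(Z_d(C))=1$. Let
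\[
R=\Bigl\{e:\psi\Bigl(\prod_{l\le d}\lambda_l^{e_l}\Bigr)=1\Bigr\}.
\]
By linearity, $\psi(Z_d(C))$ is the parity of $|R\cap\delta(C)|$. The description of $R$ has $(d+1)\log_2|\mathbb F|=O(\log n)$ bits. We made $(d+1)|\mathbb F|=\polylog n$ trials. Each runs the routine once and makes one pass over every set.
\end{proof}

It remains to find the edges $f_C$. For a vertex set $X$, define the \emph{imbalance}
\[
\imb_C(X)=\sum_{\text{ports }p\text{ at }X}\bigl([\,p\text{ is at }C\,]-[\,\text{the opposite of }p\text{ is at }C\,]\bigr).
\]
Only ports of boundary edges contribute to this sum. Suppose that membership in $X$ can be tested in $\polylog n$ time. Then one pass over $C$ computes the imbalance, by counting the ports of $C$ that are at $X$ and the ports of $C$ whose opposite is at $X$. The same is true when $p$ is restricted to an interval of port names. So if $\imb_C(X)\ne0$, binary search finds a boundary edge in $O(\log n)$ further passes.

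For $v\in C$, the imbalance of $\{v\}$ is the number of boundary edges at $v$. We can compute it for every $v\in C$ by nesting one pass inside another. This proves the following lemma.

\begin{lemma}\label{lem:witness}
With $|C|+O(\log n)$ passes over a union $C$ of clusters, we can find an edge of $\delta(C)$ or establish that there is none.
\end{lemma}

\subsection{Adding a layer}

A \emph{boundary finder} is a deterministic routine that takes a union $C$ of at most $K$ clusters and either returns an edge of $\delta(C)$ or gives up.

\begin{lemma}\label{lem:round}
Let $F_j$ be valid with excess at most $E$, where $1\le E\le n$. Suppose we have a boundary finder with the following guarantee. On any family of disjoint inputs it takes total time at most $T$, and it gives up on at most $E/K$ inputs that have a nonempty boundary. Then in time $\Ot(T+W_j)$ we can extend $F_j$ to a valid hierarchy $F_{j+1}$ with excess at most $\gamma E$. The new layer is described by $O(\log n)$ bits.
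\end{lemma}

\begin{proof}
We build an implicit graph $H$ on $V_j$ as a union of $q$ matchings from Lemma~\ref{lem:match}, adding them one at a time. At all times $H$ has degree at most $q$ and cost at most $n+q^6W_j\le q^7W_j$. By Lemma~\ref{lem:match}(i) it has at most $2E$ non-isolated vertices.

Call a component of the current $H$ a \emph{class}, and regard it as a union of clusters. Let $x=\cc(H)-\cc(G)$, which is at most $E$ initially. A \emph{target} is a class with at most $K$ clusters for which the finder returns an edge. At least $x$ classes have a nonempty boundary. At most $2E/K$ classes have more than $K$ clusters. So there are at least $x-3E/K$ targets.

To enumerate the targets, we search $H$ from each $v\in V_j$ until its class is exhausted or $K+1$ clusters are found. In the first case we run the finder if $v$ is the smallest member of the class. Each cluster is reached by at most $q^{K+1}=O(1)$ searches, so the enumeration takes time $T+\Ot(W_j)$.

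Choose $R$ for the targets by Lemma~\ref{lem:choose}, and add its matching to $H$. By Lemma~\ref{lem:match}(ii), at least a quarter of the targets are joined to another class. So $x$ falls by at least $(x-3E/K)/8$. After $q$ matchings,
\[
x\le3E/K+(7/8)^qE\le4E/K .
\]

Now apply Theorem~\ref{thm:forest} to $H$ with $W=q^7W_j$ and $N=2E$. For each seed, call \proc{Up} and \proc{Down} on all of $V_j$, and discard the seed as soon as the total cost would exceed $q^{21}W_j$. Among the other seeds keep one with the fewest roots. The new layer has cost at most $q^{21}W_j+2n\le W_{j+1}$, and the other conditions for validity follow from the theorem. The new excess is at most $4E/K+96E/K=\gamma E$. We store the seed, the numbers $W$ and $N$, and the $q$ edge sets.
\end{proof}

\begin{lemma}\label{lem:build}
Let $j=O(\log n)$ satisfy $\gamma^{j-1}n\ge1$. A valid hierarchy of depth $j$ with excess at most $\gamma^jn$ can be built deterministically in time $\Ot(\mu\gamma^{-(1+\eta)j})$. Building and navigating it uses $O(\log^2n)$ bits.
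\end{lemma}

\begin{proof}
The hierarchy $F_0$ is valid and has excess at most $n$. At depth $i<j$ we apply Lemma~\ref{lem:round} with $E=\gamma^in$. The finder makes one pass to count the vertices of $C$, and gives up if there are more than $Kn/E$. This happens for at most $E/K$ disjoint inputs. Otherwise it uses Lemma~\ref{lem:witness}. Thus $T=\Ot(\gamma^{-i}W_i)$, and the time bound follows from $W_i=\Ot(\mu\gamma^{-\eta i})$.

The stored descriptions take $O(j\log n)$ bits. It remains to bound the stack. A call to \proc{Parent} or \proc{Children} in layer $i\ge1$ passes through $O(1)$ frames, belonging to \proc{Up}, \proc{Down}, \proc{Nbr} and \proc{Mate}. It then calls \proc{Parent} in a lower layer, or lists a subtree of $F_{i-1}$.

While this listing calls \proc{Children} in a layer $i'\ge1$, it holds $O(1)$ words for each of at most $q(i-i')$ ancestors. So the stack grows by $O(i-i')$ words as the layer index falls from $i$ to $i'$. The innermost listing may hold $O(\log n)$ more nodes of layer $0$. The stack therefore has $O(j+\log n)$ words.

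The construction keeps only a constant number of such stacks at a time. Evaluating a seed makes no procedure calls, so one scratch area serves all layers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Choose $J$ so that $\eta<\eps$, and take the least $j$ with $\gamma^jn<1$. Then $\gamma^{-j}=O(n)$, so Lemma~\ref{lem:build} takes time $\Ot(\mu n^{1+\eta})$. The excess is an integer less than $1$, so the clusters are the components. We enumerate $V_j$ and list each cluster, in total time $\Ot(\mu n^\eta)$.
\end{proof}

\section{Tradeoffs and Oracles in Sublinear Writes}

Both results of this section stop the hierarchy early and finish with an explicit union--find structure. We again take $\eta<\eps$.

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Apply Lemma~\ref{lem:build} with the least $j\ge0$ such that $\gamma^jn\le S$. Then $\gamma^{-j}=O(n/S)$ and $W_j=\Ot(\mu(n/S)^\eta)$. At most $2S$ clusters have a nonempty boundary. We keep a union--find structure on them, inserting a cluster when it is first needed.

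Divide the vertices into $\lceil n/S\rceil$ intervals of length at most $S$, and make two passes over all clusters for each interval. The first pass records the cluster of every vertex in the interval. The second looks at each port whose opposite is at a vertex of the interval, and unites the two clusters if they differ. In the end every edge has been processed. One more pass finds the clusters of $s$ and $t$. The passes take time $\Ot((n/S)W_j)$ in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Apply Lemma~\ref{lem:build} with the least $j\ge0$ such that $\gamma^jn\le\mu/k$, working entirely in the symmetric memory. Then $\gamma^{-j}=O(k)$ and $W_j=\Ot(\mu k^\eta)$. Write out the $O(\log n)$ words that describe the hierarchy.

Call a node \emph{expensive} if \proc{Parent} costs more than $\theta=kW_j/\mu$ at it. There are at most $2\mu/k$ expensive nodes, and none is in layer $0$. Enumerate the nodes $\node vi$ in lexicographic order, and append each expensive node and its parent to an array. The parent of any node can now be found by binary search or by a call of cost at most $\theta$. The hierarchy has height $O(\log n)$, so the cluster of any vertex can be found with $\Ot(\theta)=\Ot(k^{1+\eta})$ operations.

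Next, go through the clusters in increasing order. For each port of a cluster, find the cluster of the opposite port. Append the clusters with a nonempty boundary to a second array, which has at most $2\mu/k$ entries. Then process all edges once more with a union--find structure on this array, using union by size and no path compression. Only successful unions write, and each writes $O(1)$ words. These steps take $\Ot(W_j+\mu\theta)$ operations.

A query finds the cluster of its vertex. It returns the union--find representative if the cluster is in the second array, and the cluster itself otherwise.
\end{proof}

\section{Dense Graphs}

We now prove Theorem~\ref{thm:main}(b). The graph is simple and its arrays are sorted, so adjacency can be tested by binary search.

Lemma~\ref{lem:witness} spends one pass on each vertex. If all degrees are about $D$, the neighborhoods of about $n/D$ vertices cover the graph, and we can spend one pass on each neighborhood instead. A pass costs about $nD$, so the total is about $n^2$. To handle unequal degrees we work in stages, starting with the low degrees.

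Fix an integer $h$, and let $\Delta=\lceil n^{1/h}\rceil$. The \emph{scale} of a vertex $x$ is $\lfloor\log_\Delta\max\{1,\deg x\}\rfloor$, a number in $\{0,\dots,h-1\}$. Call $x$ \emph{light} if it has neighbors and at least half of them have larger scale.

\begin{lemma}\label{lem:pointers}
In time $\Ot(n^2)$ we can find $O(\log n)$ integers such that every light vertex $x$ has a neighbor of larger scale at position $y\bmod\deg x$ of its array, for one of these integers $y$.
\end{lemma}

\begin{proof}
Let $n'$ be the power of two in $[n,2n)$. A uniform $y\in\{0,\dots,n'-1\}$ gives each position with probability at least $1/(2\deg x)$. It therefore serves a given light vertex with probability at least $1/4$. So some $y$ serves a quarter of the light vertices not yet served. We find such a $y$ by repeatedly halving the range, and keeping the half that has more pairs $(x,y)$ in which $y$ newly serves $x$. Each count takes time $\Ot(n^2)$. After $O(\log n)$ choices every light vertex is served.
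\end{proof}

Every vertex \emph{points} to the first neighbor of larger scale that it finds at these positions. A vertex that finds none is a \emph{sink}. Following pointers from $x$ leads in fewer than $h$ steps to a sink $\mathrm{sink}(x)$. The \emph{stage} of $x$ is the scale of $\mathrm{sink}(x)$, which is at least the scale of $x$. All of these can be computed in $\polylog n$ time.

\begin{lemma}\label{lem:centers}
For each $0\le i<h$ there is a set $D_i$ of $\Ot(n\Delta^{1-i})$ vertices of scale at most $i$, such that every sink of scale $i$ is in $D_i$ or adjacent to it. The set is described by $O(\log^2n)$ bits and has a $\polylog n$-time membership test. It can be found in time $\Ot(n^2\Delta^c)$, where $c$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $Y_0$ be the set of vertices of scale at most $i$. For $i\le1$ take $D_i=Y_0$. Now let $i\ge2$. A sink of scale $i$ is not light, so it has at least $\Delta^i/2$ neighbors in $Y_0$. We build $D_i$ as a union of sets, each of which is adjacent to a fraction $2^{-h}$ of the sinks of scale $i$ not yet served. So $O(\log n)$ sets suffice.

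To build one set, let $Y_r=\{z\in Y_{r-1}:g_r(z)=0\}$ for $r=1,\dots,i-1$. Here $g_r$ comes from Lemma~\ref{lem:gen} with $t=2$, $Q=\Delta$ and $\xi=1/200$. Call an unserved sink of scale $i$ \emph{alive} at step $r$ if it has at least $\Delta^{i-r}/2^{r+1}$ neighbors in $Y_r$. All are alive at step $0$.

Suppose a sink is alive at step $r-1$ and has $a\Delta$ neighbors in $Y_{r-1}$. Then $a\ge\Delta/2^h$. For a random $g_r$, the number $X$ of its neighbors in $Y_r$ satisfies
\[
\mathbb E[(X-a)^2]\le(1+\xi)a+3\xi a^2 .
\]
Hence $\Pr[X<a/2]\le1/10$ for large $n$. By Markov's inequality, with probability at least $4/5$ at least half of the alive sinks stay alive. With probability at least $2/3$ we have $|Y_r|\le4|Y_{r-1}|/\Delta$. So some $g_r$ achieves both. We find it by trying the whole family, with one scan of the graph for each member.

The final set $Y_{i-1}$ has $O(n\Delta^{1-i})$ vertices and is adjacent to every sink that is still alive. It is described by $O(\log n)$ bits.
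\end{proof}

Let $U_i$ consist of $D_0\cup\dots\cup D_i$ and all vertices of stage at most $i$, and put $U_{-1}=\emptyset$. Let $G_i$ be the subgraph induced by $U_i$. Then $G_{h-1}=G$, and every vertex of $U_i$ has degree less than $\Delta^{i+1}$ in $G$. For $z\in D_i$ and $0\le r\le h$, let $X_z^r$ consist of $z$ and the vertices $x$ of stage $i$ such that
\begin{itemize}
\item $\mathrm{sink}(x)$ is equal or adjacent to $z$, and
\item $x$ reaches its sink in fewer than $r$ steps.
\end{itemize}
These sets are nested in $r$, lie in $U_i$, and have $\polylog n$-time membership tests. We have $X_z^0=\{z\}$, and every vertex of $X_z^r\setminus X_z^{r-1}$ has a neighbor in $X_z^{r-1}$. The sets $X_z^h$ together cover $U_i\setminus U_{i-1}$.

\begin{lemma}\label{lem:batches}
Suppose that $C\subseteq U_i$ splits no component of $G_{i-1}$ and has a nonempty boundary in $G_i$. Then $\imb_C(X_z^r)\ne0$ for some $z\in D_i$ and some $r\le h$, where the imbalance is taken in $G_i$.
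\end{lemma}

\begin{proof}
A boundary edge does not belong to $G_{i-1}$, so it has an end in some $X_z^h$. Take the least $r$ for which $X_z^r$ contains an end of a boundary edge. No boundary edge touches $X_z^0,\dots,X_z^{r-1}$. By induction, all of $X_z^r$ lies on the same side of $C$ as $z$. The nonzero terms of $\imb_C(X_z^r)$ therefore have the same sign, and there is at least one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We build a single hierarchy in stages $i=0,\dots,h-1$. Stage $i$ adds layers as in Section~\ref{sec:conn}, with $G_i$ in place of $G$. Edges outside $G_i$ are ignored. A vertex outside $U_i$ is treated as isolated: it remains a cluster by itself, \proc{Mate} returns at once on it, and its ports are never listed.

Only the layer-$0$ trees of $U_i$ are used in stage $i$, so we can take $W_0=\Theta(n\Delta^{i+1}\log n)$. The layers of earlier stages keep their own parameters and procedures. They remain valid, because $G_{i-1}\subseteq G_i$ and the bounds $\beta^jW_0$ only increase from one stage to the next.

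When stage $i$ begins, the clusters are the components of $G_{i-1}$ and single vertices, and the excess is at most $n$. We set $E=n$ and apply Lemma~\ref{lem:round} until $E<1$. At that point the clusters inside $U_i$ are the components of $G_i$.

The boundary finder computes $\imb_C(X_z^r)$ for all $z\in D_i$ and $r\le h$. If one of these is nonzero, it finds an edge by binary search. By Lemma~\ref{lem:batches} it gives up only when the boundary is empty. It makes $O(|D_i|+\log n)$ passes over each input, and scans all $n$ vertices once per input to enumerate $D_i$. At depth $j$ its total time is therefore
\[
T=\Ot\bigl((n\Delta^{1-i}+1)\,W_j+n^2\bigr)=\Ot(n^2\Delta^2\beta^j).
\]
Each stage adds at most $1+\log_{1/\gamma}n$ layers, so $j=O(\log n)$ and $\beta^j=O(n^{h\eta})$ throughout. Including Lemmas~\ref{lem:pointers} and~\ref{lem:centers} and the final listing, the time is $\Ot(n^{2+(c+2)/h+h\eta})$. Choose $h$, and then $J$, so that $(c+2)/h+h\eta<\eps$.

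The pointers and the sets $D_i$ are described by $O(\log^2n)$ bits and are found with counters only. The rest of the space analysis is that of Lemma~\ref{lem:build}.
\end{proof}

\section{Conclusion}

The connected components of a graph have an implicit description of $O(\log^2n)$ bits, and a deterministic algorithm can find it almost as fast as a random walk covers the graph in the worst case. The hidden constants grow very quickly as $\eps$ decreases, and we make no claim of practicality.

Several questions remain. We do not know whether the space can be reduced to $O(\log n)$ at the same running time, or whether Theorems~\ref{thm:main}(b) and~\ref{thm:tradeoff} can be combined into a deterministic bound near $m+n^2/S$. We have not treated biconnectivity. On sparse graphs the quadratic time comes only from Lemma~\ref{lem:witness}, which tests whether a set that can be listed but not stored is closed under adjacency. A subquadratic deterministic test would give a subquadratic deterministic algorithm for connectivity on these graphs.

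\begin{thebibliography}{99}\small

\bibitem{AGM} K.~J. Ahn, S.~Guha, and A.~McGregor. Analyzing graph structure via linear measurements. In \emph{SODA}, 2012.

\bibitem{AKLLR} R.~Aleliunas, R.~M. Karp, R.~J. Lipton, L.~Lov\'asz, and C.~Rackoff. Random walks, universal traversal sequences, and the complexity of maze problems. In \emph{FOCS}, 1979.

\bibitem{AGHP} N.~Alon, O.~Goldreich, J.~H\aa stad, and R.~Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures and Algorithms}, 3(3), 1992.

\bibitem{Aryanfard} B.~Aryanfard, M.~Henzinger, J.~Kuszmaul, J.~Nogler, and V.~Vassilevska Williams. Connectivity in a new bounded-space dynamic model. arXiv:2611.08351, 2026.

\bibitem{BR} G.~Barnes and W.~L. Ruzzo. Undirected $s$--$t$ connectivity in polynomial time and sublinear space. \emph{Computational Complexity}, 6(1), 1996.

\bibitem{BBRRT} P.~Beame, A.~Borodin, P.~Raghavan, W.~L. Ruzzo, and M.~Tompa. A time-space tradeoff for undirected graph traversal by walking automata. \emph{SIAM J. Comput.}, 28(3), 1999.

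\bibitem{BenDavid} N.~Ben-David, G.~E. Blelloch, J.~T. Fineman, P.~B. Gibbons, Y.~Gu, C.~McGuffey, and J.~Shun. Implicit decomposition for write-efficient connectivity algorithms. arXiv:1710.02637, 2017.

\bibitem{BFGGS} G.~E. Blelloch, J.~T. Fineman, P.~B. Gibbons, Y.~Gu, and J.~Shun. Efficient algorithms with asymmetric read and write costs. In \emph{ESA}, 2016.

\bibitem{BKRU} A.~Z. Broder, A.~R. Karlin, P.~Raghavan, and E.~Upfal. Trading space for time in undirected $s$--$t$ connectivity. \emph{SIAM J. Comput.}, 23(2), 1994.

\bibitem{Edmonds} J.~Edmonds. Time-space tradeoffs for undirected $st$-connectivity on a graph automata. \emph{SIAM J. Comput.}, 27(5), 1998.

\bibitem{Feige} U.~Feige. A spectrum of time-space trade-offs for undirected $s$--$t$ connectivity. \emph{J. Comput. Syst. Sci.}, 54(2), 1997.

\bibitem{FMP} F.~E. Fich, J.~I. Munro, and P.~V. Poblete. Permuting in place. \emph{SIAM J. Comput.}, 24(2), 1995.

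\bibitem{HP} S.-E. Huang and S.~Pettie. Thorup--Zwick emulators are universally optimal hopsets. \emph{Inf. Process. Lett.}, 142, 2019.

\bibitem{KKM} B.~M. Kapron, V.~King, and B.~Mountjoy. Dynamic graph connectivity in polylogarithmic worst case time. In \emph{SODA}, 2013.

\bibitem{Kosowski} A.~Kosowski. Faster walks in graphs: A $\Ot(n^2)$ time-space trade-off for undirected $s$--$t$ connectivity. In \emph{SODA}, 2013. arXiv:1204.1136.

\bibitem{NN} J.~Naor and M.~Naor. Small-bias probability spaces: Efficient constructions and applications. \emph{SIAM J. Comput.}, 22(4), 1993.

\bibitem{Nisan} N.~Nisan. $\mathsf{RL}\subseteq\mathsf{SC}$. \emph{Computational Complexity}, 4(1), 1994.

\bibitem{NSW} N.~Nisan, E.~Szemer\'edi, and A.~Wigderson. Undirected connectivity in $O(\log^{1.5}n)$ space. In \emph{FOCS}, 1992.

\bibitem{OpenAI} OpenAI. Exact derandomization of logarithmic space: $\mathsf L=\mathsf{RL}=\mathsf{BPL}$. Preprint, github.com/openai/math, 2026.

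\bibitem{Reingold} O.~Reingold. Undirected connectivity in log-space. \emph{J. ACM}, 55(4), 2008.

\bibitem{Schwartz} J.~T. Schwartz. Fast probabilistic algorithms for verification of polynomial identities. \emph{J. ACM}, 27(4), 1980.

\bibitem{TZ} M.~Thorup and U.~Zwick. Spanners and emulators with sublinear distance errors. In \emph{SODA}, 2006.

\bibitem{Trifonov} V.~Trifonov. An $O(\log n\log\log n)$ space algorithm for undirected $st$-connectivity. In \emph{STOC}, 2005.

\end{thebibliography}

\end{document}
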